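\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\def\R{{\mathbb R}}
\def\HH{{\mathbb H}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\eps{\varepsilon}
\newcommand{\cro}[1]{\mathrm{cr}(#1)}
\newcommand{\Cr}{\mathrm{Cr}}

\title[The second term in the crossing number]{The second term in the crossing number of polynomial curve systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the least crossing number of $m$ simple closed curves on a surface of genus $g$ is
$\frac{m^2}{4\pi^2g}\left(\log\frac mg+3\log\log\frac mg+O(1)\right)^2$.
This holds for $3g\le m\le e^{c\sqrt g}$, a range that is optimal up to the value of $c$.
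\end{abstract}

\maketitle

\section{Introduction}

A closed oriented surface $\Sigma_g$ of genus $g\ge2$ has room for only $3g-3$ disjoint curves, and larger systems are forced to cross. For a system $\Gamma$ of pairwise non-isotopic essential simple closed curves, let $\cro{\Gamma}$ be the sum of the geometric intersection numbers $i(\gamma,\gamma')$ over all unordered pairs in $\Gamma$. We write $\Cr(g,m)$ for the least value of $\cro{\Gamma}$ among systems of $m$ curves.

Using a crossing inequality of Hubard and Parlier~\cite{HP}, Baader, J\"org and Parlier~\cite{BJP} proved that
$$\frac{\alpha^2}{257}\le\frac{\Cr(g,[g^{1+\alpha}])}{g^{1+2\alpha}(\log g)^2}\le\frac{9\alpha^2}{4}$$
for fixed $\alpha>0$ and large $g$, and asked whether this quotient converges. Baik~\cite{Ba} lowered the constant $\frac94$ to about $1.58$. Our main result gives both the leading term and the next one, with a uniform error.

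\begin{theorem}\label{main}
There are absolute constants $c,C>0$ with the following property. Let $m\ge3g$ and $\lambda=\log(m/g)$. Then
$$\frac{2\pi}{m}\sqrt{g\,\Cr(g,m)}\ \ge\ \lambda+3\log\lambda+\frac18\max\left(0,\log\frac{\lambda^2}{g}\right)-C.$$
If $\lambda\le c\sqrt g$, then also
$$\frac{2\pi}{m}\sqrt{g\,\Cr(g,m)}\ \le\ \lambda+3\log\lambda+C.$$
\end{theorem}

For systems of polynomial size, this reads
$$\Cr(g,[g^{1+\alpha}])=\frac{g^{1+2\alpha}}{4\pi^2}\Big(\alpha^2(\log g)^2+6\alpha\log g\,\log\log g+O_\alpha(\log g)\Big).$$
In particular, the limit in the question of~\cite{BJP} is $\alpha^2/4\pi^2$. The second term matters when one asks how many curves can have a given average intersection number. The leading term only gives the asymptotics of the logarithm of that number, whereas Theorem~\ref{main} gives the number itself, up to a bounded factor. The first inequality also shows that the second one fails when $\lambda/\sqrt g\to\infty$.

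The coefficient $3$ depends on the curves being simple. It comes from a counting result that holds on all hyperbolic surfaces. Let $X=\HH/G$ be a complete oriented hyperbolic surface of finite area~$a$. A point is \emph{$\rho$-thick} if every non-trivial element of $G$ moves it by at least $\rho$. A line in $\HH$ is \emph{simple} if it crosses none of its translates. A segment is \emph{almost simple} if some simple line passes within distance $1$ of both its endpoints. Put $\omega(t)=\min(1,t)^{1/8}$. Constants implied by $O$, $\lesssim$ and $\gtrsim$ are absolute unless indicated.

\begin{theorem}\label{arcs}
Let $x,y\in\HH$ be $\rho$-thick, with $0<\rho\le1$, and let $k\ge1$. The number of $h\in G$ for which $[x,hy]$ is almost simple and of length at most $k$ is
$$\lesssim\rho^{-5}\,\frac{e^k}{k^2}\;\omega\!\left(\frac{a}{k^2}\right).$$
\end{theorem}

The plan of attaching a hyperbolic metric to a curve system and then counting geodesics is that of~\cite{HP}. We replace their circle packings by Thurston's shear coordinates~\cite{Th} and Kraft's inequality from coding theory. Our computation is modelled on the curve $e^{-x}+e^{-y}=1$, which is both Vershik's limit shape for partitions~\cite{V} and Bonahon's relation for Liouville currents~\cite{Bo}. Torkaman~\cite{To} has related bounds for entropy in terms of self-intersection. The proof of Theorem~\ref{arcs} draws on the gaps between simple geodesics~\cite{BS,Mc}, on mean porosity~\cite{KR}, and on last-intersection arguments for random walks~\cite{La}. The role of the length scale $\sqrt g$ for simple geodesics is known from random surfaces and expanders~\cite{WX,DS}.

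Section~\ref{sec:arcs} contains the proof of Theorem~\ref{arcs}. The lower and the upper bound of Theorem~\ref{main} follow in Sections~\ref{sec:lower} and~\ref{sec:upper}.

\section{Counting almost simple arcs}\label{sec:arcs}

It suffices to count the almost simple segments $[x,hy]$ of length between $k$ and $k+1$, for a large integer $k$. We call them \emph{arcs} and parametrise them by $[0,k]$ at constant speed. A \emph{time} is an integer in $[0,k]$. The \emph{reversal} of an arc, translated so as to start at $y$, is an arc for the pair $(y,x)$, and its time $k-s$ is identified with the time $s$.

Unless stated otherwise, $\partial\HH$ is measured by angles at $x$. We use thin triangles freely, mostly in the following form. Let $d(x,p)=t$, and consider the points $\eta\in\partial\HH$ for which $[p,\eta)$ makes an angle of at least $\beta$ with $[p,x]$. Then $[x,\eta)$ is $O_\beta(1)$-close to $[x,p]\cup[p,\eta)$, and $\eta$ is within $O_\beta(e^{-t})$ of the direction of $p$. On these points, the angle measure at $x$ is comparable to $e^{-t}$ times that at $p$.

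For a set $\A$ of arcs, let $\mu_s(\A)$ be the measure of the $e^{-s}$-neighbourhood of the set of their directions. It decreases with $s$, and
\begin{equation}\label{mass}
\#\A\lesssim\rho^{-2}e^k\mu_k(\A).
\end{equation}
Let $\Lambda$ be the set of endpoints of simple lines that meet the closed ball $B(x,1)$. The direction of every arc is within $O(e^{-k})$ of $\Lambda$.

\subsection*{Gaps}
Call an arc \emph{exceptional} if it contains a point $z$ with $d(x,z)\ge\sqrt k$ such that some $h\ne1$ moves both $x$ and $z$ by at most $d(x,z)/10$. For $d(x,z)\in[n,n+1]$ there are $O(\rho^{-2}e^{n/10})$ candidates for $h$. Let $h^+,h^-$ be the attracting and repelling fixed points of $h$, which coincide if $h$ is parabolic. In the disc model centred at $x$,
$$\sinh\frac{d(z,hz)}2=\sinh\frac{d(x,hx)}2\cdot\frac{|z-h^+|\,|z-h^-|}{1-|z|^2}.$$
So the direction of the arc is within $O(\rho^{-1/2}e^{-19n/40})$ of $h^+$ or $h^-$. By~\eqref{mass}, there are $O(\rho^{-5}e^{k-\sqrt k/3})$ exceptional arcs. We discard them, as well as the arcs with exceptional reversal.

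\begin{lemma}\label{gap}
For every $R$ there is $D$ with the following property. Let $z$ be a point of an arc with $d(x,z)\ge\sqrt k$. Let $h\in G$ satisfy $D\le d(z,hz)\le d(x,z)/20$, suppose that $z$ is within $R$ of $[x,hz]$, and put $t=d(x,hz)$. Then the $O_R(e^{-t})$-neighbourhood of the direction of $hz$ contains an interval of length $\gtrsim_Re^{-t}$ disjoint from $\Lambda$.
\end{lemma}

\begin{proof}
The angle at $z$ between $x$ and $hz$ is at least some $\beta=\beta(R)>0$, and the angle at $z$ between $hz$ and $h^+$ is $O(e^{-D/2})$. Let $I$ be the set of endpoints of the rays from $z$ that meet $B(x,2)$. For large $D$, and seen from $z$, this is a short interval at distance at least $\beta/2$ from $h^+$.

The displacement of $h$ does not increase along $[z,h^-)$. Hence $h^-\in I$ would give $d(x,hx)\le d(z,hz)+4$, and the arc would be exceptional. So $I$ lies in one component of $\partial\HH\setminus\{h^\pm\}$. Order this component in the direction in which $h$ moves it, and let $J$ be its part beyond $I$. If $\xi\in I$ and $\eta\in hJ$, then $\xi<h\xi<\eta<h\eta$, so the line $(\xi,\eta)$ is not simple.

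Seen from $hz$, the interval $hJ$ has length at least $\beta/2$. It thus contains an interval $H$ of length $\beta/8$ at an angle of at least $\beta/8$ from $x$. Seen from $x$, the interval $H$ has the required size and position. A line that meets $B(x,1)$ and ends in $H$ passes within $O_R(1)$ of $hz$, hence of $z$. As $d(x,z)$ is large, its other endpoint lies in $I$. Therefore $H\cap\Lambda=\emptyset$.
\end{proof}

Let $j\ge\sqrt k$ be an integer, and let $C_1\ge2$ be a constant, fixed in Lemma~\ref{free}. A time $s$ is \emph{$j$-porous} for an arc with direction $\theta$ if the set
\begin{equation}\label{pores}
\{\eta:\ |\eta-\theta|\le C_1e^{-s},\ \operatorname{dist}(\eta,\Lambda)\ge e^{-s-11j}\}
\end{equation}
has measure at least $e^{-s}/C_1$.

\begin{lemma}\label{porous}
If each arc of $\A$ has at least $w$ times in $[0,T]$ that are $j$-porous, then $\mu_T(\A)\lesssim e^{-c_1w/j}$, with $c_1>0$ absolute.
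\end{lemma}

\begin{proof}
For each time $s\le T$, choose a maximal $e^{-s}$-separated set of directions of arcs for which $s$ is $j$-porous. Around each of them take the interval $B$ of radius $C_1e^{-s}$, and let $E_B\subset B$ be the set~\eqref{pores}. The distance from a point of $E_B$ to $\Lambda$ lies between $e^{-s-11j}$ and $O(e^{-s})$. So each point belongs to $O(j)$ of the sets $E_B$.

Put $N=\sum 1_B$ and let $M$ be the Hardy--Littlewood maximal operator. For $\phi\ge0$ and $q\ge2$,
$$\int N\phi\lesssim\sum_B\int_{E_B}M\phi\lesssim j\int M\phi\lesssim jq\,\|\phi\|_{q/(q-1)}.$$
Hence $\|N\|_q\lesssim jq$. On the set measured by $\mu_T(\A)$ we have $N\ge w$. The claim is trivial for bounded $w/j$. Otherwise, apply Markov's inequality with $q$ a small multiple of $w/j$.
\end{proof}

\subsection*{Free times}
Let $R$ be a large absolute constant, specified in the proof of Lemma~\ref{loops}, and let $D$ be given by Lemma~\ref{gap} for $2R$. A time $s\in[300j,k-300j]$ is \emph{$j$-free} for an arc $\sigma$ if $\sigma(s)$ is $1$-thick and there is a set $U$ of rays from $\sigma(s)$, of angle measure at least $1$, such that:
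\begin{enumerate}
\item each ray of $U$ makes an angle of at least $\pi/4$ with both halves of $\sigma$;
\item its initial segment of length $10j$ is at distance more than $R$ from all points $hz$ with $h\in G$, $z\in\sigma([s-j,s+j])$ and $d(z,hz)\ge D$.
\end{enumerate}

\begin{lemma}\label{free}
If $C_1$ is large enough, every time $s\in[300j,k-300j]$ that is not $j$-free for $\sigma$ is $j$-porous for $\sigma$ or for its reversal.
\end{lemma}

\begin{proof}
Suppose that $z=\sigma(s)$ is not $1$-thick. Taking powers, we find $h$ with $D\le d(z,hz)\le D+1$. After possibly reversing $\sigma$, the angle at $z$ between $x$ and $hz$ is at least $\pi/2$. Lemma~\ref{gap} then applies with $t=s+O(1)$, and the middle third of the resulting gap shows that $s$ is porous.

Otherwise, the rays satisfying (1) but not (2) have measure at least $\pi-1$. After possibly reversing $\sigma$, a set of rays of measure at least $1$ violates (2) with $z\in\sigma([s-j,s])$. Seen from $x$, their endpoints form a set of measure $\gtrsim e^{-s}$ within $O(e^{-s})$ of the direction of $\sigma$. For such an endpoint $\eta$, the ray $[x,\eta)$ passes within $O(1)$ of $z$ and within $R+O(1)$ of $hz$. Lemma~\ref{gap} applies, with $d(z,hz)\le12j$ and $s-O(1)\le t\le s+10j+O(1)$. So $\eta$ lies in an interval of length $O(e^{-t})$ containing a gap of comparable length, whose middle third lies in~\eqref{pores}. Vitali's covering lemma completes the proof.
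\end{proof}

Fix $j$ and a set $\A$ of arcs. Let $\A_s$ consist of those for which $s$ is $j$-free, and let $P_s$ be a maximal $1$-separated subset of $\{\sigma(s):\sigma\in\A_s\}$. Note that $e^{-s}\#P_s\lesssim\mu_s(\A)$. For $p\in P_s$ and an integer $r\in[2j,3j]$, let $Y_{p,r}$ be the union of the balls $B(\sigma(s+r),1)$ over all $\sigma\in\A_s$ with $d(\sigma(s),p)\le1$. We define functions on $X$ by
$$f_{p,r}=e^{-r}\sum_{h\in G}1_{hY_{p,r}},\qquad F_{s,r}=e^{-s}\sum_{p\in P_s}f_{p,r}.$$

\begin{lemma}\label{loops}
Let $S$ be a set of at most $j$ consecutive times, all at least $T$. Then
$$\sum_{s\in S}\sum_{r=2j}^{3j}\|F_{s,r}\|_2^2\lesssim\mu_T(\A).$$
\end{lemma}

\begin{proof}
We have $\|f_{p,r}\|_2^2=e^{-2r}\sum_h\operatorname{area}(Y_{p,r}\cap hY_{p,r})$. Put $d=d(p,hp)$. The intersection is empty unless $d\le2r+O(1)$, and it lies in a ball of radius $r-d/2+O(1)$. As $p$ is $1$-thick, the terms with $d\le3j$ contribute $O(e^{3j/2-r})$. Therefore
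$$\sum_r\|f_{p,r}\|_2^2\lesssim e^{-j/2}+\sum_{h\in G_p}e^{-d(p,hp)},$$
where $G_p$ is the set of $h$ with $d>3j$ for which one of the intersections is non-empty. By Cauchy--Schwarz, $\|F_{s,r}\|_2^2\lesssim\mu_T(\A)\,e^{-s}\sum_p\|f_{p,r}\|_2^2$. So it remains to prove
\begin{equation}\label{lasso}
\sum_{s\in S}\sum_{p\in P_s}\sum_{h\in G_p}e^{-s-d(p,hp)}\lesssim1.
\end{equation}

Fix a triple $(s,p,h)$ and put $t=s+d(p,hp)$. There are $r$ and $\sigma\in\A_s$ with $d(\sigma(s),p)\le1$ and $d(\sigma(s+r),hp)\le r+O(1)$. So $[p,hp]$ follows $\sigma$ for a length of at least $3j/2-O(1)$. Consequently, $[x,h\sigma(s)]$ has length $t+O(1)$ and follows $\sigma$ up to time $s+j$. Let $U$ be the set of rays given by the freeness of $s$. Let $E(s,p,h)$ consist of the endpoints of those rays of $hU$ that make an angle of at least $1/4$ with $[h\sigma(s),x]$. This set has measure $\gtrsim e^{-t}$. Thus~\eqref{lasso} follows once we show that every $\eta$ lies in $O(1)$ of these sets.

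Among the triples whose set contains $\eta$, let $(s,p,h)$ have the least $t$, and let $(s',p',h')$ be another one. Then $0\le t'-t\le5j$. Let $\zeta=[x,\eta)$, and let $\nu\in U$ be the ray ending at $h^{-1}\eta$, both with unit speed. The points $z=\sigma(s')$ and $p'$ are within $O(1)$ of $\zeta(s')$. The points $h\nu(t'-t)$ and $h'p'$ are within $O(1)$ of $\zeta(t')$. Hence the distance from $h^{-1}h'z$ to $\nu(t'-t)$ is at most an absolute constant, which does not depend on $R$ or $D$. We take $R$ larger than this constant.

Now (2) gives $d(z,h^{-1}h'z)<D$, so $d(z,\nu(t'-t))\le R+D$. By (1), both $|s'-s|$ and $t'-t$ are $O(1)$. It follows that $d(p,p')$ and $d(hp,h'p)$ are $O(1)$. Since $p$ is $1$-thick, this leaves $O(1)$ choices for $(s',p',h')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arcs}]
Consider the scales $j=100^i\lceil\sqrt k\rceil\le10^{-6}k$, for $i\ge0$. Call an arc \emph{$j$-regular} if at most $\sqrt{jk}$ times are $j$-porous for it or for its reversal. By Lemma~\ref{porous} and~\eqref{mass}, only $O(\rho^{-2}e^k/k^3)$ arcs are not regular at the smallest scale. We discard them, and sort the others by the largest scale $j$ at which they are regular.

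Fix $j$, and put $w=\sqrt{jk}$ and $T=k-4w$. Then $1000j\le w\le k/1000$. If $j$ is not the top scale, each arc of this class has at least $5w$ times that are $100j$-porous, either all for the arc or all for its reversal. By symmetry, it suffices to count the set $\A$ of arcs of the first kind. At least $w-1$ of these times lie in $[0,T]$, so Lemma~\ref{porous} gives
\begin{equation}\label{gain1}
\mu_T(\A)\lesssim e^{-c_2\sqrt{k/j}}
\end{equation}
with $c_2>0$ absolute. At the top scale we let $\A$ be the whole class, and~\eqref{gain1} is trivial.

By Lemma~\ref{free}, for every arc of $\A$ at least a quarter of the times in each of the intervals
$$S_0=[w,3w],\qquad S_1=[k-4w,k-\tfrac52w],\qquad S_2=[k-2w,k-\tfrac12w]$$
are $j$-free. For $s\in S_0$ we have
$$\mu_T(\A_s)\le\mu_{s+r}(\A_s)\lesssim\|F_{s,r}\|_1\le\sqrt a\,\|F_{s,r}\|_2.$$
Averaging over $s$ and $r$ and using Lemma~\ref{loops}, we get
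\begin{equation}\label{gain2}
\mu_T(\A)\lesssim\sqrt a/j.
\end{equation}

Now let $s\in S_1$, $s'\in S_2$ and $l=s'-s-2r\ge0$. Write $F'$ for the functions built from the reversed arcs. The operator $V$ on $L^2(X)$ induced by the kernel $1_{\{d(z,z')\le l+3\}}$ on $\HH$ has norm $O(e^l)$. Unfold $\langle F_{s,r},VF'_{k-s',r}\rangle$ into a sum over $h\in G$. An arc $\sigma=[x,hy]$ in $\A_s\cap\A_{s'}$ contributes $\gtrsim e^{l-k}$ to the term $h$, through the unit balls around $\sigma(s+r)$ and $\sigma(s'-r)$. Hence
$$\#(\A_s\cap\A_{s'})\lesssim e^k\,\|F_{s,r}\|_2\,\|F'_{k-s',r}\|_2.$$
We average over $s,s',r$ and apply Cauchy--Schwarz, Lemma~\ref{loops}, \eqref{gain1} and~\eqref{gain2}:
$$\#\A\lesssim\frac{e^k}{j^2}\sqrt{\mu_T(\A)}\lesssim\frac{e^k}{j^2}\,e^{-\frac{c_2}4\sqrt{k/j}}\,\omega(a/j^2).$$
The sum over all scales is $O(e^kk^{-2}\omega(a/k^2))$. Since $a\ge2\pi$, the $O(\rho^{-5}e^k/k^3)$ discarded arcs also fit into the stated bound.
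\end{proof}

\begin{corollary}\label{closed}
For large $L$, every closed hyperbolic surface of genus $n$ has $O(ne^L/L^3)$ simple closed geodesics with length in $[L-1,L]$.
\end{corollary}

\begin{proof}
Fix $\rho_0$ below the Margulis constant, so small that all points within distance $2$ of a $1$-thick point are $\rho_0$-thick. Take a maximal $1$-separated set in the $\rho_0$-thick part; it has $O(n)$ points. Each passage of one of our geodesics within distance $1$ of such a point gives an almost simple segment $[x,hx]$ of length $L+O(1)$, which determines the geodesic. Every geodesic has at least one such passage.

In total, $O(ne^L/L^3)$ of these segments were discarded above. The remaining $O(ne^L/L^2)$ are $1$-thick at half of their times or more. A geodesic that gives one of the latter spends a length $\gtrsim L$ in the $\rho_0$-thick part, so it gives $\gtrsim L$ different segments.
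\end{proof}

\section{Estimating the crossing number from below}\label{sec:lower}

Let $\Gamma$ be a system of $m\ge3g$ curves. Put $\chi=2g-1$, and define $L,\eps>0$ and $L_0$ by
$$\cro{\Gamma}=\frac{m^2L^2}{2\pi^2\chi},\qquad\eps=\frac{\pi^2\chi}{mL},\qquad L_0=\lambda+3\log\lambda-\log\omega(g/\lambda^2).$$
It suffices to show $L\ge L_0-O(1)$. So we may assume that $\lambda$ is large and that $L\le L_0\le\lambda+4\log\lambda$.

\subsection*{A metric adapted to the curves}
Put the curves in minimal position, puncture $\Sigma_g$ away from them, and choose an ideal triangulation. Taken with both orientations, the curves become $2m$ closed reduced paths in the dual trivalent graph. A \emph{step} is a passage of one of them through a triangle. It has a \emph{gate}, meaning the triangle together with the side of entry, and a \emph{turn} $\tau$, which is $0$ for left and $1$ for right. There are $6\chi$ gates.

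Order the steps at a gate $q$ from left to right, by following their lifts backwards until they part. If $n_0$ of them turn left and $n_1$ turn right, tile $[-\eps n_0,\eps n_1]$ by intervals of length $\eps$, one for each step, in this order. This makes the turn a function $\tau_q(u)$ of the \emph{position} $u$. Extend it to $\R$ by $0$ on the left and by $1$ on the right, and put
$$r_q(u)=\int_{-\infty}^u\tau_q=u+\int_u^\infty(1-\tau_q).$$

The steps that reach $q$ after a left turn lie to the left of those that reach it after a right turn. The two groups meet at the position $s_q=\eps(n_{01}-n_{10})$, where $n_{\tau'\tau}$ counts the steps at $q$ with previous turn $\tau'$ and turn $\tau$. Thus the interval of a step at $q$ is translated onto that of the next step, at $q'$, by
\begin{equation}\label{move}
u\mapsto s_{q'}+r_q(u)\ \ \text{if }\tau=1,\qquad u\mapsto s_{q'}+u-r_q(u)\ \ \text{if }\tau=0.
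\end{equation}

Reversing the curves shows that $s_q$ is the same for the two gates of an edge. Also $\sum_qs_q=0$, since a closed path switches from left to right turns as often as from right to left. As there is only one puncture, the $s_q$ are the shear coordinates of a complete hyperbolic surface $X$ of area $2\pi\chi$.

Explicitly, place the triangle of $q$ at $(0,\infty,-1)$ in the upper half-plane, where $0$ and $\infty$ are the left and right ends of the side of entry. The previous triangle is then $(0,\infty,e^{s_q})$. For each step, let $e^v$ be the backward endpoint, in this chart, of the lifted closed geodesic. Changing charts shows that $v$ also evolves by~\eqref{move}, with $r_q$ replaced by
$$b(v)=\log(1+e^v).$$

A \emph{thread} is an oriented curve together with a position $u$ in the interval of each of its steps, compatible with~\eqref{move}. Choose a thread uniformly at random, and let $\sum$ denote summation over its steps. For functions $\phi_q\ge0$,
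$$\E\sum\phi_q(u)\le\langle\phi\rangle,\qquad\text{where}\quad\langle\phi\rangle=\frac{L}{2\pi^2\chi}\sum_q\int_\R\phi_q(u)\,du.$$
We omit the index $q$ from now on.

\subsection*{Four lengths}
Define the \emph{cost} of a turn by $\kappa(t)=\kappa_\tau(t)=b(t)-\tau t>0$. Then $e^{-\kappa_0}+e^{-\kappa_1}=1$ and
$$|\kappa'|=1-e^{-\kappa}\ge\tfrac12e^{-|t|},\qquad0<\kappa''\le\min(|\kappa'|,e^{-|t|}).$$
In particular, $\log\kappa$ and $\log|\kappa'|$ are $1$-Lipschitz. Let $\psi(t)=\max(-1,\min(t,1))$, and set
$$\xi=r-b,\qquad f=\psi(e^{|u|}\xi),\qquad\theta(u)=-\frac15\int_0^uf,\qquad\Xi=\langle\xi f\rangle.$$
The function $\xi$ decays exponentially at $\pm\infty$, and $\xi f\ge f^2e^{-|u|}$. To a thread, or to a part of it, we assign the lengths
\begin{align*}
\ell_0&=\sum\kappa(u),&\ell_1&=\sum\kappa(u+\theta(u)),\\
\ell_2&=\sum\kappa(u-\psi(v-u)),&\ell_X&=\sum\kappa(v).
\end{align*}
The crossing number controls $\ell_0$, whereas Theorem~\ref{arcs} concerns $\ell_X$. The next two lemmas show that if $\ell_X$ is larger than $L$ on average, then $\ell_1$ or $\ell_2$ is smaller than $L$ by a comparable amount.

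\begin{lemma}\label{mean}
We have $\E\ell_0\le L$ and $\E\ell_1\le L-\Xi/10$.
\end{lemma}

\begin{proof}
An \emph{inversion} is a pair of steps at one gate in which the left one turns right and the right one turns left. It determines two lifts with linked endpoints, together with one end of their common path. The curves are simple, so there are at most $2\cro{\Gamma}$ inversions.

At a gate without inversions, $\int\kappa(u)\,du=\int\log(1+e^{-|u|})\,du=\pi^2/6$. Exchanging two neighbouring steps so as to create an inversion adds $\eps^2$. Hence
$$\langle\kappa(u)\rangle\le\frac{L}{2\pi^2\chi}\left(\pi^2\chi+2\eps^2\cro{\Gamma}\right)=L.$$

Since $\kappa'(u)=-\xi'(u)$ and $\kappa''(u+t)\le e^{|t|-|u|}$, Taylor's formula gives
$$\kappa(u+\theta)-\kappa(u)\le-\xi'\theta+(e^{|\theta|}-1-|\theta|)\,e^{-|u|}.$$
The first term integrates to $\int\xi\theta'=-\frac15\int\xi f$. For the second, work on $u\ge0$; the other half-line is symmetric. Put $F=\int_0^u|f|\le u$ and $H=e^{F/5}-1-F/5$, so that $|\theta|\le F/5$ and $H'\le H/5+F|f|/25$. Integration by parts gives $\int He^{-u}=\int H'e^{-u}$ and $\int F^2e^{-u}=2\int F|f|e^{-u}$. With Cauchy--Schwarz, we obtain
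$$\int He^{-u}\le\frac1{20}\int F|f|e^{-u}\le\frac1{10}\int f^2e^{-u}\le\frac1{10}\int\xi f.$$
So $\langle\kappa(u+\theta)\rangle\le L-\Xi/10$.
\end{proof}

For a step of a thread, put $\delta=|v-u|$ and $D=|\kappa(v)-\kappa(u)|$. Let $\Delta=\sum D\psi(\delta)$. Note that
\begin{equation}\label{Dlow}
D\ge\psi(\delta)|\kappa'(u)|/e\ge\psi(\delta)e^{-|u|}/6.
\end{equation}

\begin{lemma}\label{stable}
We have $\E\Delta\lesssim\Xi$, and every thread satisfies $\ell_X+\ell_2\le2\ell_0+O(\Delta)$.
\end{lemma}

\begin{proof}
By~\eqref{move}, the value of $\delta$ at the next step satisfies $\delta_+\le\delta-D+|\xi|$, and $D\le\delta$. Let $\Psi(t)=\int_0^t\psi$. As $\psi$ is concave on $[0,\infty)$,
$$\Psi(\delta_+)\le\Psi(\delta)-\tfrac12D\psi(\delta)+|\xi|\psi(\delta)+|\xi|\psi(|\xi|).$$
The last term is at most $\xi f$. If $|\xi|>D/4$, then~\eqref{Dlow} gives $\psi(\delta)\le24|f|$. So in all cases $|\xi|\psi(\delta)\le\frac14D\psi(\delta)+24\xi f$. Summing around the thread yields $\Delta\le100\sum\xi f$, and hence the first claim.

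For the second, consider $\kappa(v)+\kappa(u-\psi(v-u))-2\kappa(u)$. This is $O(\delta^2|\kappa'(u)|)$ if $\delta\le1$, and at most $D+O(|\kappa'(u)|)$ otherwise. By~\eqref{Dlow}, both bounds are $O(D\psi(\delta))$.
\end{proof}

For $i\in\{0,1,2\}$, the \emph{$i$-state} of a step of a thread consists of its gate, its turn and $\lfloor u\rfloor$, together with $\lfloor v\rfloor$ if $i=2$.

\begin{lemma}\label{kraft}
Fix an $i$-state, $T\in\R$ and $0<\eta\le1$. Consider the finite paths that some thread follows right after a step in this state, with $\ell_i$-length at most $T$ and with the last step contributing at least $\eta$. There are $O(e^T/\eta)$ such paths.
\end{lemma}

\begin{proof}
A path is a word $W$ in the turns $0,1$. The state confines $(u,v)$ to a unit square; for $i\ne2$ we ignore $v$. Apply the monotone maps~\eqref{move} for the turn of the state and for the turns of $W$. The image is a rectangle, and we write $|W|\le2$ for the sum of its side lengths. The derivatives of the two maps in~\eqref{move} add up to $1$, so $|W0|+|W1|=|W|$.

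On this rectangle, the argument of $\kappa$ in the definition of $\ell_i$ ranges over an interval $[t_0,t_1]$ of length at most $2|W|$. Define $\hat\ell(\emptyset)=0$ and $\hat\ell(W\tau)=\hat\ell(W)+\kappa_\tau(t_\tau)$. Then $\hat\ell\le\ell_i$ along any of our threads. Moreover, the last step of each path to be counted raises $\hat\ell$ by at least $\eta'=e^{-4}\eta$.

We claim that $\Phi(W)=\exp(2|W|-\hat\ell(W))$ satisfies $\Phi(W0)+\Phi(W1)\le\Phi(W)$, that is,
$$e^{-\kappa_0(t_0)-2|W1|}+e^{-\kappa_1(t_1)-2|W0|}\le1.$$
By convexity, it is enough to check the cases $|W1|=|W|$ and $|W0|=|W|$. As $\kappa$ is $1$-Lipschitz, the left side is then at most $e^{-\kappa_0(t)}+e^{-\kappa_1(t)}=1$, with $t=t_1$ and $t=t_0$ respectively.

Among our paths with $\hat\ell\in(t-\eta',t]$, none is a prefix of another. So their values of $\Phi$ sum to at most $\Phi(\emptyset)\le e^4$, and there are at most $e^{t+4}$ of them. Now sum over $t=T,T-\eta',T-2\eta',\dots$
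\end{proof}

\subsection*{A first estimate}
Call a step \emph{contrary} if it turns right with $u<0$, or left with $u>0$. There are at most $12\chi$ oriented curves without contrary steps. To see this, consider only the steps of these curves, and select at each gate the rightmost one and the last one with $u<0$. Suppose that a curve has no selected step. Then the right neighbour of any of its steps makes the same turn, and remains its right neighbour forever. This is impossible, as distinct steps have distinct futures.

For $i\in\{0,1\}$, a contrary step contributes at least $\max(\log2,\frac45|u|)$ to $\ell_i$. Read each remaining thread starting right after a contrary step. If $\ell_i\le T$, there are $O(g(1+T))$ possible states, so Lemma~\ref{kraft} gives $\PP(\ell_i\le T)\lesssim(1+T)e^{T-\lambda}$ for $T\ge0$. Hence
\begin{equation}\label{crude}
\PP(\ell_i\le\lambda-\log\lambda-t)\lesssim e^{-t}\qquad(i\in\{0,1\},\ t\ge0).
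\end{equation}
Together with Lemmas~\ref{mean} and~\ref{stable}, this shows that $\Xi$, $\E\Delta$ and $\E|\ell_0-\lambda|$ are all $O(\log\lambda)$.

For each thread, let $A$ be the least positive integer such that the steps with $|u|>A$ contribute at most $\lambda/4$ to $\ell_0$. For $t\ge1$,
$$\int_t^\infty u(1-\tau)\le2\int_{t/2}^\infty(u-t/2)(1-\tau)=2\int_{t/2}^\infty\big(\log(1+e^{-u})+\xi\big),$$
and similarly on the negative half-line. Since $|\xi|\le e^{-|u|}+\xi f$, we get $\langle\kappa(u)1_{|u|>t}\rangle\lesssim\lambda e^{-t/2}+\Xi$. Therefore
$$\PP(A>t)\lesssim e^{-t/2}+\lambda^{-1}\log\lambda.$$
Call a thread \emph{good} if $|\ell_0-\lambda|\le\sqrt\lambda$, $\Delta\le\sqrt\lambda$ and $A\le\log\lambda$, and \emph{bad} otherwise. Then
\begin{equation}\label{good}
\PP(\text{bad})\lesssim\lambda^{-1/2}\log\lambda,\qquad\E(A\,1_{\text{good}})\lesssim1.
\end{equation}

A step of a good thread is \emph{marked} if $|u|\le A$ and $\delta\le1$. By~\eqref{Dlow}, the steps with $|u|\le A$ and $\delta>1$ contribute $O(A\Delta)$ to $\ell_0$. So the marked steps contribute at least $\lambda/2$. Each contributes at most $2A$, so there are at least $\lambda/(4A)$ of them. A marked step contributes at least $e^{-O(A)}$ to each of the four lengths, and it has one of $O(gA)$ states.

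\subsection*{Using simplicity}

\begin{lemma}\label{count}
Fix $i\in\{0,1,2\}$, integers $A,Q\ge1$ and $T\in\R$. Let $M$ be the number of oriented curves that carry a good thread with this value of $A$, with $\ell_i\le T$ and with $\ell_X\le\ell_i+Q$. Then
$$M\le e^{O(A)}Q^7\,m\,e^{T-L_0}.$$
\end{lemma}

\begin{proof}
Note that $me^{-L_0}=g\lambda^{-3}\omega(g/\lambda^2)$. Lemma~\ref{kraft} gives $M\le e^{O(A)}ge^T$, which suffices if $Q\ge\sqrt\lambda$. Otherwise, put $n=\lceil\lambda/(4A)\rceil$ and $k=\lfloor n/(4Q)\rfloor\ge1$. On each of the $M$ curves, fix a thread as in the statement and $n$ of its marked steps, numbered cyclically.

For $t$ modulo $n$ and $k<d\le2k$, cut the thread right after the marked steps $t$ and $t+d$. This gives a path $W$, ending with the step $t+d$, and a complementary path $B$, ending with the step $t$. We obtain $Mnk$ distinct pairs $(W,B)$. For fixed $d$, each step lies in $W$ for exactly $d$ values of $t$. Hence the mean of
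$$Z=\ell_X(W)+\ell_i(B)$$
over all pairs is at most $T+2kQ/n\le T+1$. Also, $\ell_X(W)\ge ke^{-O(A)}$.

Suppose that $B$ and the state preceding it are given. Then the triangles of the steps $t$ and $t+d$ are known. Lift the first one to $\HH$. The path $W$ is determined by the lift of the second one at which it arrives. Let $o,o'$ be the centres of these two lifts. The lifted geodesic is a simple line, and it passes within $O(A)$ of $o$ and $o'$, because $|v|\le A+1$ at both steps.

The map~\eqref{move} for $v$ has derivative $e^{-\kappa(v)}$, and the angle measure at the centre of a triangle is comparable to $e^{-|v|}dv$. So at the backward endpoint of the line, the angle measure at $o'$ has density $e^{-\ell_X(W)+O(A)}$ with respect to the one at $o$. The logarithm of this density is a difference of Busemann functions, and it follows that $d(o,o')=\ell_X(W)+O(A)$.

The inscribed discs of the triangles embed in $X$, so their centres are $1$-thick. Hence a ball of radius $O(A)$ around a centre is covered by $e^{O(A)}$ unit balls with $e^{-O(A)}$-thick centres. By Theorem~\ref{arcs}, for $l\ge1$ there are at most $e^{O(A)}e^ll^{-2}\omega(g/l^2)$ choices of $W$ with $\ell_X(W)\le l$.

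We count $B$ by Lemma~\ref{kraft}, and sum over $l=\lceil\ell_X(W)\rceil\ge ke^{-O(A)}$. For all $z\in\R$, this gives
$$\#\{(W,B):Z\le z\}\le Ne^z,\qquad N=e^{O(A)}\,g\,\omega(g/k^2)/k.$$
So the $j$-th smallest value of $Z$ is at least $\log(j/N)$, and the mean of $Z$ is at least $\log(Mnk/N)-1$. Therefore $M\le Ne^{T+2}/(nk)$. Since $n\ge k\gtrsim\lambda/(AQ)$, the lemma follows.
\end{proof}

We now complete the proof of the lower bound. Let $\ell=\min(\ell_0,\ell_1,\ell_2)$ on good threads and $\ell=\min(\ell_0,\ell_1)$ on bad ones. Put $K=L-\E\ell$. By Lemma~\ref{mean}, we have $K\ge\Xi/10\ge0$ and $\E(\ell_0-\ell)\le K$. On good threads, let $Q=\max(1,\lceil\ell_X-\ell\rceil)$. Lemma~\ref{stable} gives $Q\le1+2(\ell_0-\ell)+O(\Delta)$, so
$$\E(Q\,1_{\text{good}})\lesssim1+K.$$

Summing Lemma~\ref{count} over $i$, $A$ and $Q$, we find, for a large constant $C_2$,
$$\PP\big(\text{good},\ \ell+C_2A+9\log Q\le L_0-t\big)\lesssim e^{-t}.$$
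By~\eqref{good} and Jensen's inequality, good threads therefore contribute at most $O(\log(2+K))$ to $\E(L_0-\ell)$. By~\eqref{crude} and~\eqref{good}, bad threads contribute at most $5\log\lambda\cdot\PP(\text{bad})+O(1)=O(1)$. Hence
$$L=K+\E\ell\ge L_0+K-O(\log(2+K))\ge L_0-O(1).$$
This proves the lower bound in Theorem~\ref{main}.

\section{Families of curves with few crossings}\label{sec:upper}

Our systems consist of simple closed geodesics of length about $L$, on surfaces whose genus is of order $L^2$. We will form $\Sigma_g$ as a connected sum of such surfaces.

Let $V_{n,r}(t_1,\dots,t_r)$ be the Weil--Petersson volume in genus $n$ with $r$ geodesic boundary components. Write $V_{n,r}$ for its value at zero, and $V_n=V_{n,0}$. We use the following facts about the Weil--Petersson random surface of large genus $n$.
\begin{enumerate}
\item The expected number of non-separating simple closed geodesics with length in $[L-1,L]$ is $\frac1{2V_n}\int_{L-1}^LV_{n-1,2}(t,t)\,t\,dt$, by~\cite{M1}.
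\item We have $V_{n-1,2}/V_n\to1$ by~\cite{M2}, and, by~\cite{MP,NWX},
$$\frac{V_{n-1,2}(t,t)}{V_{n-1,2}}\ge\left(1-O\Big(\frac{t^2}n\Big)\right)\left(\frac{\sinh(t/2)}{t/2}\right)^2.$$
\item The spectral gap exceeds a positive absolute constant with probability tending to $1$. For small fixed $\rho$, the systole is less than $\rho$ with probability $O(\rho^2)$. Both facts are in~\cite{M2}.
\end{enumerate}

Fix a large integer $C_3$. Let $L$ be a large integer and let $C_3L^2\le n\le2C_3L^2$. By (1) and (2), the expected number of simple closed geodesics with length in $[L-1,L]$ is $\gtrsim e^L/L$. By Corollary~\ref{closed}, this number is always $O(e^L/L)$. So it is $\gtrsim e^L/L$ with probability bounded away from zero. By (3), there is a surface $X=\HH/G$ of genus $n$, with systole and spectral gap $\gtrsim1$, on which the set $\Gamma_X$ of these geodesics satisfies
$$\#\Gamma_X\gtrsim e^L/L.$$

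\begin{lemma}\label{average}
If $\gamma,\gamma'$ are independent and uniform in $\Gamma_X$, then
$$\E\,i(\gamma,\gamma')\le\frac{L^2+O(L)}{2\pi^2n}.$$
\end{lemma}

\begin{proof}
Let $M_r$ be the operator that averages over circles of radius $r$. By the spectral gap and the decay of spherical functions, its norm on functions of mean zero in $L^2(X)$ is $O(e^{-c_3r})$, for an absolute $c_3\in(0,1)$. Apply this to the projections of the indicator functions of two unit balls, and integrate over $r$. We get, for all $p,q\in\HH$ and $t\ge L/2$,
\begin{equation}\label{lattice}
\#\{h\in G:d(q,hp)\le t\}\lesssim e^t/n+e^{(1-c_3)t}\lesssim e^t/n.
\end{equation}

Orient $\gamma$, choose a uniform point on it, and lift one period to a segment $[p,hp]$ with midpoint $q$. Choose $p'$ and $q'$ uniformly in $B(p,1)$ and $B(q,1)$. The path $[p',q']\cup[q',hp']$ projects to a closed curve $\tilde\gamma$ homotopic to $\gamma$, of length at most $L+4$. Its two segments have the same distribution. By~\eqref{lattice}, the density of $(p',q')$ on $(\HH\times\HH)/G$ is
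$$\lesssim\frac{\#\{h:d(q',hp')\le L/2+2\}}{L\,\#\Gamma_X}\lesssim\frac{e^{-L/2}}n.$$
Describe the segment by its initial vector $v\in T^1X$ and its length $t\in[L/2-3,L/2+2]$. The Jacobian is $\sinh t$, so the probability density $\phi(v,t)$ is $O(1/n)$. In particular, $\|\phi\|_2^2\lesssim1/n$.

Let $F(x,\vartheta)$ be the expected density of arc length of $\tilde\gamma$ on $T^1X$, and put $f(x)=\int_0^{2\pi}F(x,\vartheta)\,d\vartheta$. Two independent copies of $\tilde\gamma$ are almost surely transverse. Their expected number of intersection points is
$$\int_X\iint F(x,\vartheta)F(x,\vartheta')\,|\sin(\vartheta-\vartheta')|\,d\vartheta\,d\vartheta'\,dx\le\frac2\pi\int_Xf^2.$$
The inequality holds because $|\sin|$ has mean $2/\pi$ and none of its other Fourier coefficients is positive.

Let $\varphi\in L^2(X)$ have mean zero, and let $\gamma_v$ be the geodesic with initial vector $v$. Then
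$$\int_{T^1X}\Big(\int_0^t\varphi(\gamma_v(s))\,ds\Big)^2dv=2\pi\int_0^t\!\!\int_0^t\langle\varphi,M_{|s-s'|}\varphi\rangle\,ds\,ds'\lesssim t\,\|\varphi\|_2^2.$$
By Cauchy--Schwarz against $\phi$, we get $|\langle f,\varphi\rangle|\lesssim\sqrt{L/n}\,\|\varphi\|_2$. As $\int_Xf\le L+4$, it follows that
$$\int_Xf^2\le\frac{(L+4)^2}{4\pi(n-1)}+O\Big(\frac Ln\Big),$$
which proves the lemma.
\end{proof}

Now let $m\ge3g$, and put $L=\lceil\lambda+3\log\lambda+C_4\rceil$ for a large constant $C_4$. If $\lambda\le c\sqrt g$ and $c$ is small, then $g\ge C_3L^2$. So we can write $g=n_1+\dots+n_r$ with $C_3L^2\le n_i\le2C_3L^2$. Choose a surface $X_i$ of genus $n_i$ as above, and put $m_i=\lceil mn_i/g\rceil$. For large $C_4$, we have $m_i\le4C_3L^2e^\lambda\le\#\Gamma_{X_i}$.

By Lemma~\ref{average}, a random subset of $\Gamma_{X_i}$ of size $m_i$ has expected crossing number at most $m_i^2(L^2+O(L))/(4\pi^2n_i)$. Fix a subset that meets this bound, and form the connected sum of the $X_i$ along discs disjoint from the curves. The curves remain essential and pairwise non-isotopic, as one sees by collapsing all summands but one. Since $\sum m_i\ge m$ and $m_i\le(1+L^{-2})mn_i/g$, we conclude that
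$$\Cr(g,m)\le\frac{L^2+O(L)}{4\pi^2}\sum_i\frac{m_i^2}{n_i}\le\frac{m^2}{4\pi^2g}\,\big(L+O(1)\big)^2.$$
This completes the proof of Theorem~\ref{main}.

\begin{rem}
The construction has about $ge^L/L^3$ curves. One factor $L$ is the denominator in the prime geodesic theorem, and the other two are the genus of a summand. Our proofs do not determine the bounded term in Theorem~\ref{main}. As a heuristic only, a Poisson model for self-intersections predicts that a proportion $\exp(-L^2/(4\pi^2n))$ of the closed geodesics of length about $L$ in genus $n$ is simple. Optimising over $n$ then suggests the value below.
\end{rem}

\begin{question}
Suppose that $\lambda\to\infty$ and $\lambda/\sqrt g\to0$. Does
$$\frac{2\pi}{m}\sqrt{g\,\Cr(g,m)}-\lambda-3\log\lambda$$
converge to $-\log(2\pi^2)$?
\end{question}

\end{document}
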